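\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\lav}{\underline{{\rm av}}}
\newcommand{\uav}{\overline{{\rm av}}}

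\begin{document}

\title[Tate classes modulo $p$]{Tate classes modulo $p$ and the big de Rham-Witt cohomology of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field that satisfies the Mumford-Tate conjecture. We prove a local-global principle: a de Rham class on $A$ is a Hodge class if and only if, at almost every prime, it is congruent modulo $p$ to some crystalline Tate class. In particular, a class that is algebraic modulo almost every prime is a Hodge class. We deduce that for abelian schemes over smooth $\Z$-algebras, under the same hypothesis, the Frobenius invariants of big de Rham-Witt cohomology are the Hodge classes. At each prime, Witt vectors of an explicit bounded length suffice.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a smooth $\Z$-algebra and $X$ a smooth proper $R$-scheme with flat de Rham cohomology. Chatzistamatiou \cite{Ch} showed that the modules $H^j_{dRW}(X/\W_S(R))$, where $S$ runs through the finite truncation sets contained in a truncation set $Q$, form with their Frobenius operators an object $H^j_{dRW}(X/\W(R))$ of a rigid $\otimes$-category $\mathcal{C}_{Q,R}$. Such a realization comes with a Tate conjecture. The morphisms
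$$
\mathbf{1}(-i)\to H^{2i}_{dRW}(X/\W(R))
$$
should come from algebraic cycles, and in particular should be Hodge classes.

The closest classical question is due to Ogus \cite{Og}. He predicted that a de Rham class $s$ of degree $2i$ on an abelian variety over a number field is a Hodge class if $\varphi_v(s)=p^is$ for almost all crystalline Frobenius operators $\varphi_v$, and he proved this in the CM case. The case $i=1$ follows from Bost's algebraization theorem \cite{Bo}, \cite[\S7.4]{An}. Tang \cite{Ta} deduced Ogus' conjecture from the Mumford-Tate conjecture for abelian varieties over $\Q$ with connected $\ell$-adic monodromy, and proved it for several families over other number fields.

The hypothesis of Ogus is an exact $p$-adic equality. A morphism in $\mathcal{C}_{Q,R}$ does not provide this equality, even if $Q$ contains all positive integers (Remark \ref{remark-weaker}). Our main theorem uses only the first $p$-adic digit of $s$.

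\begin{introthm}[cf.~Theorem \ref{thm-main}]\label{intro-1}
Let $A$ be an abelian variety over a number field $K$ that satisfies the Mumford-Tate conjecture. A class $s\in H^{2i}_{dR}(A/K)$ is a Hodge class if and only if for almost all places $v$ there exists $t_v\in H^{2i}_{crys}(A_v/W(k_v))$ with
$$
\varphi_v(t_v)=p^it_v,\qquad s\equiv t_v \pmod p .
$$
\end{introthm}

No compatibility between the classes $t_v$ is required. Ogus' hypothesis is the special case $t_v=s$. If $A$ also satisfies the Hodge conjecture, we obtain a local-global principle for cycles: \emph{a de Rham class is algebraic if and only if it is algebraic modulo almost every prime} (Corollary \ref{corollary-cycles}).

For de Rham-Witt cohomology the consequence is the following.

\begin{introthm}[cf.~Theorem \ref{thm-dRW}]\label{intro-2}
Let $R$ be a smooth $\Z$-algebra that is a domain. Let $A$ be an abelian scheme of relative dimension $g$ over $R$ whose generic fibre satisfies the Mumford-Tate conjecture. Let $1\leq i\leq g$ and $n=i\binom{2g}{2i}$. If the truncation set $Q$ contains $p^n$ for almost all primes $p$, then
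$$
\Hom_{\mathcal{C}_{Q,R}}\big(\mathbf{1}(-i),H^{2i}_{dRW}(A/\W(R))\big)\otimes \Q\xrightarrow{\ \cong\ }
\{\text{Hodge classes in } H^{2i}_{dR}(A/R)\otimes\Q\}.
$$
\end{introthm}

We have not been able to remove the Mumford-Tate hypothesis. It enters only through the equality of the ranks of the Mumford-Tate group and of the $\ell$-adic monodromy group. The conjecture is known for CM abelian varieties \cite{Po}, in dimension at most three (see \cite{Lo}), and for $\End(A_{\bar K})=\Z$ outside a thin set of dimensions \cite{Pi}. It is stable under products \cite{Co}. Both theorems are therefore unconditional for all products of such varieties. The principle for cycles is unconditional for products of elliptic curves and for powers of abelian varieties of dimension at most three \cite{MZ}. With the recent preprint \cite{OAI} it also covers all CM abelian varieties.

Two difficulties arise when $s$ is only congruent to a Tate class. The stabilizer of $s$ need not contain any Frobenius element. Moreover, the reduction of a Tate class may be a degenerate tensor: for a supersingular elliptic curve over $\mathbb{F}_p$ with invariant differential $\omega$, and $p\geq 5$, the nilpotent tensor $\omega\otimes\omega$ is such a reduction.

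In Section \ref{section-average} we bound the rank of Frobenius on a fixed quotient of $H^1_{dR}$ from below, on average over $v$. In Section \ref{section-Cartier} we apply this bound to Kempf's destabilizing filtration and find that $s$ has a closed orbit under the symplectic group. These two sections concern arbitrary abelian varieties. In Section \ref{section-Hodge}, Luna's slice theorem moves the Frobenius tori into the stabilizer of $s$, and a second application of the bound shows that the stabilizer contains the Mumford-Tate group. Section \ref{section-dRW} treats de Rham-Witt cohomology.

The method of Section \ref{section-average} descends from the work of the Chudnovskys \cite{CC} and Bost \cite{Bo}. Weighting the primes by $\log p/p$ follows Gasbarri, Herblot and Tang (see \cite{Ta}). We use Laurent's interpolation determinants, and the theory of Frobenius tori is Serre's.

\section{Frobenius on average}\label{section-average}

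\subsection{Notation}

\subsubsection{}
Let $K$ be a number field. ``Almost all'' means all but finitely many. Any finite collection of objects of finite type over $K$ extends over $\OO_K[1/N]$ for some $N$, so it can be reduced at almost all places $v$. We write $p$ for the residue characteristic of $v$, and $\sigma$ for the Frobenius of $\OO_v=W(k_v)$. A property holds for \emph{most} $v$ if it holds on a set of places of degree one that has natural density one. Both notions are preserved by finite extensions of $K$.

For a bounded real function $v\mapsto c_v$, let $\lav(c)$ and $\uav(c)$ be the lower and upper limit, as $x\to\infty$, of
$$
\frac{1}{\log x}\sum_{p<x}\ \sum_{v\mid p}\frac{[K_v:\Q_p]}{[K:\Q]}\,c_v\,\frac{\log p}{p}.
$$
These numbers do not change under finite extensions of $K$. The constant function $1$ has average $1$. A set of places of degree one of natural density one has average $1/[K:\Q]$.

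\subsubsection{}\label{subsubsection-E}
For an abelian variety $B/K$ set $H(B)=H^1_{dR}(B/K)$ and $F=H^0(B,\Omega^1)$. For almost all $v$, the $\sigma$-linear crystalline Frobenius $\varphi_v$ acts on $H(B)$ over $\OO_v$. Modulo $p$ its kernel is $F$. Its image is the conjugate filtration, which we denote by $C_v$.

Let $E$ be the universal vector extension of the dual variety $B^\vee$. Then $\Lie\,E=H(B)$, the vector part of $E$ is $F$, and the $p$-th power of an invariant derivation modulo $p$ is given by $\varphi_v$ (see \cite[\S2.3]{Ta}).

If a connected subgroup of $E_{\bar K}$ has image $B'\neq 0$ in $B^\vee_{\bar K}$, then it contains the image of the universal vector extension of $B'$. Its Lie algebra therefore contains $\varepsilon H(B)$ for some non-zero idempotent $\varepsilon\in\End(B_{\bar K})\otimes\Q$.

\subsection{Interpolation}

Let $\GG$ be a connected commutative algebraic group of dimension $n$ over $K$. We fix one of Serre's projective embeddings \cite{Se1}, with $X_0\neq 0$ at the origin. Let $\mathcal{R}_D$ be the space of functions $P/X_0^D$ on $\GG$, with $P$ homogeneous of degree $D$. The following lemma is of the type proved by Masser and Fischler \cite{Fi}. We include a proof, which follows Masser's idea of translating a linear relation.

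\begin{lemma}\label{lemma-interpolation}
Let $\ww\subset\Lie\,\GG$ be a subspace of dimension $k>0$ such that
\begin{equation}\label{equation-semistable}
\dim(\ww\cap\Lie\,\GG')\leq \tfrac{k}{n}\dim\GG'
\end{equation}
for all connected subgroups $\GG'\subset\GG_{\bar K}$. There is a constant $c$ such that, for $D\geq cT^{k/n}$, every polynomial of degree $<T$ on $\ww$ is the truncated Taylor series of $f\circ\exp$ for some $f\in\mathcal{R}_D$.
\end{lemma}

\begin{proof}
Suppose that $0\neq f\in\mathcal{R}_D$ vanishes at the origin to order $T_0$ along $\ww$. Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} gives a connected subgroup $\GG'\neq\GG$ with
$$
T_0^{\,k-\dim(\ww\cap\Lie\,\GG')}\ll D^{\,n-\dim\GG'}.
$$
By \eqref{equation-semistable} we get $T_0\leq c_1D^{n/k}$.

Near $(0,0)$ write $x+y=(A_0(x,y):A_1(x,y):\cdots)$, with forms $A_j$ of some degree $d$ in $x$ and $A_0(0,0)\neq0$. Set $u=A_0(x,y)/X_0(x)^d$.

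Let $\xi\in{\rm Sym}(\ww)$ be a non-zero differential operator of order $t$ such that $(\xi f)(0)=0$ for all $f\in\mathcal{R}_{dD}$. For $f\in\mathcal{R}_D$, the function $x\mapsto u(x,y)^Df(x+y)$ belongs to $\mathcal{R}_{dD}$. Applying $\xi$ at $x=0$ yields a linear differential equation for $f(y)$ along $\ww$. Its principal part is $u(0,y)^D\xi_t$, where $\xi_t$ is the top homogeneous part of $\xi$. Hence $\xi_t$ kills the lowest homogeneous part of $f\circ\exp$ on $\ww$.

These lowest parts span a space of dimension $\dim\mathcal{R}_D\gg D^n$, and they have degree at most $c_1D^{n/k}$. The operator $\xi_t$ maps the forms of degree $m$ onto the forms of degree $m-t$. Therefore
$$
D^n\ll t\cdot D^{(k-1)n/k},
$$
that is, $t\gg D^{n/k}$. The lemma follows by duality.
\end{proof}

\subsection{The rank inequality}

\begin{proposition}\label{proposition-rank}
Let $B/K$ be an abelian variety of dimension $a$. Let $\pi:H(B)\to U$ be a linear map to a space of dimension $h>0$. Suppose that $\pi$ maps $\varepsilon H(B)$ onto $U$, over $\bar K$, for every non-zero idempotent $\varepsilon\in\End(B_{\bar K})\otimes\Q$. Set $b=\dim\pi(F)$, and let $r_v$ be the rank modulo $p$ of the restriction of $\pi\circ\varphi_v$ to $\ker\pi$. Then
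$$
\lav(r)\geq\frac{h}{2}\Big(1-\frac{h}{a+b}\Big).
$$
\end{proposition}

\begin{proof}
Set $\GG=E/(F\cap\ker\pi)$, and let $\ww\subset\Lie\,\GG$ be the image of $\ker\pi$. Their dimensions are $n=a+b$ and $k=n-h$. We may suppose $k>0$.

\emph{1.Step:} The determinant. If a connected subgroup $\GG'$ lies in the vector part of $\GG$, then $\ww\cap\Lie\,\GG'=0$. Otherwise $\Lie\,\GG'$ maps onto $U$ by \ref{subsubsection-E}, and the intersection has dimension $\dim\GG'-h$. In both cases \eqref{equation-semistable} holds.

Let $T$ be large and $D=\lceil cT^{k/n}\rceil$. Fix a basis $\partial_1,\dots,\partial_k$ of $\ww$. Let $J$ be the number of $\alpha\in\Z_{\geq0}^k$ with $|\alpha|<T$, and let $\Sigma$ be the sum of their lengths $|\alpha|$. Thus $\Sigma\asymp JT$. By Lemma \ref{lemma-interpolation} there are monomials $f_1,\dots,f_J\in\mathcal{R}_D$ such that
$$
\Delta:=\det\big(\partial^\alpha f_j(0)/\alpha!\big)_{\alpha,j}\in K^\times .
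$$
All implied constants below are independent of $T$.

\emph{2.Step:} Archimedean places. The exponential map is given in projective coordinates by entire functions $\theta_l$ with $\log|\theta_l(z)|\leq c_2(1+|z|^2)$ \cite{Se1}. Multiplication by $\theta_0^D$ is triangular on Taylor coefficients, and so changes $\log|\Delta|$ by $O(JD)$. On the polydisc of radius $(T/D)^{1/2}$, the entire functions $\theta_0^D\cdot (f_j\circ\exp)$ are bounded by $e^{O(T)}$. Cauchy's inequality gives
$$
\log|\Delta|\leq-\frac{\Sigma}{2}\log\frac{T}{D}+O(JT)=-\Sigma\cdot\frac{h}{2n}\log T+O(\Sigma).
$$

\emph{3.Step:} Finite places. At each fixed finite place the exponential map converges near $0$, so $\log|\Delta|_v\leq O(\Sigma)$. We may therefore discard finitely many places. For the others, $\GG$ has a smooth model over $\OO_v$ on which the $f_j$ are regular along the zero section. If $p\geq T$ then $\Delta$ is $v$-integral.

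Suppose $p<T$ and write $r=r_v$. An $\OO_v$-linear change of basis of $\ww$ multiplies $\Delta$ by a unit. We may thus assume that for each $l>r$ there is an integral $\eta_l\in\ww$ with $\partial_l^p\equiv\eta_l$ modulo $p$. The operator
$$
\prod_{l\leq r}\partial_l^{\alpha_l}\ \prod_{l>r}\partial_l^{\alpha_l-p\lfloor\alpha_l/p\rfloor}\,(\partial_l^p-\eta_l)^{\lfloor\alpha_l/p\rfloor}
$$
equals $\partial^\alpha$ plus terms of lower order. Its values on the $f_j$ have valuation at least $\sum_{l>r}\lfloor\alpha_l/p\rfloor$. Since ${\rm ord}_p(\alpha!)\leq\sum_l\lfloor\alpha_l/p\rfloor+|\alpha|/(p^2-p)$, row operations show that
$$
-{\rm ord}_p(\Delta)\leq\sum_{|\alpha|<T}\Big(\sum_{l\leq r}\frac{\alpha_l}{p}+\frac{|\alpha|}{p^2-p}\Big)
=\Sigma\cdot\Big(\frac{r_v}{kp}+\frac{1}{p^2-p}\Big).
$$

\emph{4.Step:} We insert these bounds into the product formula and divide by $\Sigma\log T$. This gives $\lav(r)/k\geq h/2n$, which is the assertion.
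\end{proof}

\subsection{Two consequences}

\subsubsection{}\label{subsubsection-setup}
Let $A/K$ be an abelian variety of dimension $g$, and $H=H(A)$. A polarization gives a symplectic form on $H$, for which $F$ and $C_v$ are Lagrangian. We enlarge $K$ so that it is Galois over $\Q$, all endomorphisms and all Hodge classes on powers of $A$ are defined over $K$ \cite{De}, and $\End(A)\otimes K$ is a product of matrix algebras.

Let $M\subset\GSp(H)$ be the de Rham form of the Mumford-Tate group. It is connected and reductive, it contains the scalars, and its commutant is $\End(A)\otimes K$. Thus $H$ is a direct sum of absolutely irreducible $M$-modules $H_e=eH$, where the $e$ are primitive idempotents of $\End(A)\otimes K$.

\begin{lemma}\label{lemma-twist}
Let $\pi:H_e\to U$ be a surjection onto a space of dimension $h>0$. Set $b=\dim\pi(eF)$ and $a=\frac12[K:\Q]\dim H_e$. Define $c_v=0$ if $v$ has degree one and $\varphi_v$ preserves $\ker\pi$ modulo $p$, and $c_v=\dim\pi(eC_v)$ otherwise. Then
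$$
\lav(c)\geq\frac h2\Big(1-\frac{h}{a+b}\Big).
$$
\end{lemma}

\begin{proof}
The algebra $\End(A)\otimes K$ acts up to isogeny on $A\otimes_\Z\OO_K$. Let $B$ be the factor cut out by $e$. Decomposing under the action of $K\subset\End(B)\otimes\Q$ we find
$$
H(B)=\bigoplus_{\tau\in{\rm Gal}(K/\Q)}H_{\tau(e)},
$$
so that $\dim B=a$. The projectors ${\rm pr}_\tau\in\End(B)\otimes K$ onto the summands are Galois conjugate.

Let $\varepsilon\in\End(B)\otimes\Q$ be a non-zero idempotent. If ${\rm pr}_1$ vanished on $\varepsilon H(B)$, so would all ${\rm pr}_\tau$, which is impossible. Hence ${\rm pr}_1(\varepsilon H(B))$ is a non-zero $M$-submodule of $H_e$, and equals $H_e$. Proposition \ref{proposition-rank} therefore applies to $\pi\circ{\rm pr}_1$.

The conjugate filtration of $B$ projects onto $eC_v$. At a place of degree one, Frobenius is linear and preserves each summand. Thus $r_v\leq c_v$.
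\end{proof}

\begin{corollary}\label{corollary-semistable}
For every subspace $W\subset H$ we have $\uav(\dim W\cap C_v)\leq\frac12\dim W$.
\end{corollary}

\begin{proof}
Equivalently, the image of $C_v$ in any quotient $U$ of $H$ has lower average dimension at least $\frac12\dim U$. For a quotient of $H_e$, this follows from Lemma \ref{lemma-twist} on letting $[K:\Q]$ tend to infinity. In general, filter $H$ by partial sums of the $H_e$, and $U$ by their images. The rank of $C_v\to U$ is at least the sum of the ranks on the graded pieces.
\end{proof}

\begin{corollary}\label{corollary-idempotent}
Let $z\in\End_K(H)$ be an idempotent that commutes with $\End(A)$. Suppose that
\begin{itemize}
\item[(i)] $z$ preserves $F$, and preserves $C_v$ for almost all $v$;
\item[(ii)] for most $v$, $z$ commutes modulo $p$ with $\varphi_v$ and with $p\varphi_v^{-1}$.
\end{itemize}
Then $z$ acts on each $H_e$ as $0$ or as $1$.
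\end{corollary}

\begin{proof}
Otherwise one of $ze$ and $(1-z)e$ is an idempotent $y$ of rank $h$ with $0<h\leq\frac12\dim H_e$. Let $y^\dagger$ be its adjoint for the symplectic form. As $F$ and $C_v$ are Lagrangian and stable under $y$, we have
$$
\dim yF+\dim y^\dagger F=h=\dim yC_v+\dim y^\dagger C_v .
$$
At a place of degree one, $\varphi_v^\dagger=p\varphi_v^{-1}$. So for most $v$ both $y$ and $y^\dagger$ commute with $\varphi_v$ modulo $p$.

Apply Lemma \ref{lemma-twist} to $H_e\to yH$ and to $H_{e^\dagger}\to y^\dagger H$, and add the results. With $b=\dim yF$ we obtain
$$
h\Big(1-\frac{1}{[K:\Q]}\Big)\geq\frac h2\Big(2-\frac{h}{a+b}-\frac{h}{a+h-b}\Big)>h\Big(1-\frac ha\Big).
$$
This contradicts $h\leq a/[K:\Q]$.
\end{proof}

\section{Cartier classes}\label{section-Cartier}

\subsection{Definition and first properties}

\subsubsection{}
We keep the notation of \ref{subsubsection-setup}, and enlarge $K$ whenever this is convenient. Choose a symplectic basis of $H$ whose first half spans $F$. Let $\mu$ be the cocharacter of $\GSp=\GSp_{2g}$ with weight $1$ on $F$ and weight $0$ on the other basis vectors. Since $\varphi_v$ has multiplier $p$ and is divisible by $p$ on $F$, we have
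$$
\varphi_v=\gamma_v\,\mu(p)\,\sigma,\qquad\gamma_v\in\Sp(\OO_v).
$$
Over $k_v$, the cocharacter $\mu_v(x)=x\,\gamma_v\mu(x)^{-1}\gamma_v^{-1}$ has weight $1$ on $C_v$ and weight $0$ on a complement.

By a \emph{representation} we mean an algebraic representation $V$ of $\GSp$ over $\Q$ on which the scalars act trivially. The operator $\Phi_v=\gamma_v\mu(p)\sigma$ acts on $V(K_v)$. For example, $H^{2i}_{dR}(A/K)(i)$ is the space of $K$-points of a representation, and there $\Phi_v=p^{-i}\varphi_v$.

\begin{definition}
Let $s\in V(K)$. We call $s$ a \emph{Cartier class} if for almost all $v$ there is $t\in V(\OO_v)$ such that $\Phi_v(t)\in V(\OO_v)$ and
$$
t\equiv s\equiv\Phi_v(t)\pmod p.
$$
We say that $s$ is \emph{Tate modulo $v$} if there is such a $t$ with $\Phi_v(t)=t$.
\end{definition}

Hodge classes are fixed by $\Phi_v$ \cite[Theorem 4.14]{Og}, \cite{Bl}, and so they are Cartier classes.

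\begin{lemma}\label{lemma-Cartier}
\begin{itemize}
\item[(i)] Tuples of Cartier classes are Cartier classes. So are their images under equivariant polynomial maps defined over $\Q$.
\item[(ii)] The Cartier classes in the trivial representation are the rational numbers.
\item[(iii)] A Cartier class that is a $K$-linear combination of Hodge classes is a Hodge class.
\item[(iv)] Let $s$ be a Cartier class, and $\bar s$ its reduction at $v$. For almost all $v$ the limits
$$
s_F=\lim_{x\to0}\mu(x)\bar s,\qquad s_C=\lim_{x\to0}\mu_v(x)\bar s
$$
exist, and $s_C=\gamma_v\sigma(s_F)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i). Such maps commute with $\Phi_v$ and are integral at almost all $v$.

For (ii). The condition reads $s^p\equiv s$ at almost all $v$. Apply Chebotarev's theorem.

For (iii). Since $M$ is reductive, the coefficients are obtained by pairing with Hodge classes in the dual representation. Apply (i) and (ii).

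For (iv). Decompose $\sigma(t)=\sum t_j$ by the weights of $\mu$. Since $\sum p^jt_j=\gamma_v^{-1}\Phi_v(t)$ is integral, $t_j\equiv0$ for $j<0$. Hence $s_F$ exists and $\sigma(s_F)\equiv t_0$. Moreover $\gamma_v^{-1}s\equiv t_0+\sum_{j<0}p^jt_j$, which gives the assertion on $s_C$.
\end{proof}

\subsection{Unstable vectors}

\subsubsection{}
Each cocharacter $\nu$ of $\GSp$ defines a decreasing filtration of $H$, whose stabilizer is a parabolic subgroup $P_\nu$. Any two such filtrations are split by a common maximal torus. The trace form on the cocharacters of that torus defines a pairing $(\lambda,\nu)$, which depends only on the two filtrations.

Let $\lambda$ be a cocharacter of $\Sp$, and let $W_j\subset H$ be the sum of its weight spaces of weight $\geq j$. For $j\geq1$ the space $W_j$ is isotropic. If $\nu$ has weight $1$ on a Lagrangian $L$ and weight $0$ on a complement, then a common symplectic eigenbasis shows that
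\begin{equation}\label{equation-pairing}
(\lambda,\nu)=\sum_{j\geq1}\big(2\dim(W_j\cap L)-\dim W_j\big).
\end{equation}

\subsubsection{}\label{subsubsection-Kempf}
For a non-zero vector $y$, let $m(y,\nu)$ be the least weight of $\nu$ that occurs in $y$. Suppose that $0\neq s\in V(K)$ is \emph{unstable}, that is, the closure of its orbit contains $0$. Let $\lambda$ be an optimal cocharacter of $\Sp$ for $s$ in the sense of Kempf \cite{Ke}, and set $m=m(s,\lambda)>0$.

By the theorem of Kirwan and Ness \cite[\S9]{Ne}, the component of $s$ of weight $m$ is semistable for the part of the centralizer of $\lambda$ that is orthogonal to $\lambda$. Explicitly, there is a homogeneous polynomial $f$ of degree $d>0$ on $V_{\geq m}$ with $f(s)\neq0$ and
\begin{equation}\label{equation-semiinvariant}
f(\nu(x)y)=x^{dm(\lambda,\nu)/(\lambda,\lambda)}f(y)
\end{equation}
for all $y\in V_{\geq m}$ and all cocharacters $\nu$ of $P_\lambda$. We may assume that $\lambda$ and $f$ are defined over $K$. Then the same holds over $\bar k_v$ for almost all $v$.

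Every cocharacter $\nu$ can be conjugated into $P_\lambda$ by the unipotent radical $R_u(P_\nu)$. Comparing orders at $x=0$ in \eqref{equation-semiinvariant} gives
\begin{equation}\label{equation-Kempf}
m(y,\nu)\leq m\,\frac{(\lambda,\nu)}{(\lambda,\lambda)}\qquad\text{for all $\nu$ and all $y\in V_{\geq m}$ with $f(y)\neq0$.}
\end{equation}

\begin{proposition}\label{proposition-unstable}
A non-zero Cartier class is not unstable.
\end{proposition}

\begin{proof}
Suppose that $s\neq 0$ is an unstable Cartier class, and use the notation of \ref{subsubsection-Kempf}.

\emph{1.Step:} The set of $v$ with $(\lambda,\mu_v)=0$ has average $1$.

By Lemma \ref{lemma-Cartier}(iv) we have $m(\bar s,\mu_v)\geq0$. So the integers $(\lambda,\mu_v)$ are non-negative by \eqref{equation-Kempf}. On the other hand, their upper average is at most $0$, by \eqref{equation-pairing} and Corollary \ref{corollary-semistable}.

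\emph{2.Step:} If $(\lambda,\mu_v)=0$, then $\varphi_v$ preserves every $W_j$ modulo $p$, and $(\lambda,\mu)=0$.

We work over $\bar k_v$. Choose $u\in R_u(P_{\mu_v})$ and $u'\in R_u(P_\mu)$ such that $\nu=u\mu_vu^{-1}$ and $\nu'=u'\mu u'^{-1}$ are cocharacters of $P_\lambda$. The vectors
$$
y=\lim_{x\to0}\nu(x)\bar s=us_C,\qquad y'=\lim_{x\to0}\nu'(x)\bar s=u's_F
$$
lie in $V_{\geq m}$, and $f(y)=f(\bar s)\neq0$ by \eqref{equation-semiinvariant}.

Set $\gamma=u\gamma_v\sigma(u')^{-1}$. Lemma \ref{lemma-Cartier}(iv) gives $y=\gamma\sigma(y')$. Thus $\lambda'=\gamma\sigma(\lambda)\gamma^{-1}$ satisfies $m(y,\lambda')\geq m$, and \eqref{equation-Kempf} implies
$$
(\lambda,\lambda')\geq(\lambda,\lambda)=(\lambda',\lambda').
$$
By the Cauchy-Schwarz inequality, $\lambda$ and $\lambda'$ define the same filtration. In other words, $\gamma\sigma(W_j)=W_j$ for all $j$.

The projector $\nu'(0)=u'\mu(0)$ of $H$ has kernel $F$ and preserves $W_j$. Since $u$ is the identity on $C_v$, we have
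$$
\gamma\circ\sigma\circ\nu'(0)=u\circ\varphi_v=\varphi_v .
$$
It follows that $\varphi_v(W_j)\subset W_j$. It also follows that $\gamma\sigma$ maps $W_j\cap{\rm im}\,\nu'(0)$ bijectively onto $W_j\cap C_v$. Hence
$$
\dim(W_j\cap C_v)=\dim W_j-\dim(W_j\cap F),
$$
and \eqref{equation-pairing} gives $(\lambda,\mu)=-(\lambda,\mu_v)=0$.

\emph{3.Step:} We use Bost's theorem \cite[Theorem 2.3]{Bo} in the form proved in \cite[\S2.3]{Ta}: a $K$-subspace of the Lie algebra of a commutative algebraic group is the Lie algebra of an algebraic subgroup, provided that it is closed under $p$-th powers at a set of places of average $1$.

By the first two steps, $W_1$ is the Lie algebra of a subgroup of the universal vector extension of $A^\vee$. The symplectic form vanishes on $W_1$, but it is non-degenerate on $\varepsilon H$ for each idempotent $\varepsilon\in\End(A)\otimes\Q$. So $W_1\subset F$ by \ref{subsubsection-E}. Now \eqref{equation-pairing} gives $(\lambda,\mu)=\sum_{j\geq1}\dim W_j>0$, contrary to the second step.
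\end{proof}

\begin{thm}\label{thm-closed}
On any abelian variety over a number field, the orbit of a Cartier class under $\GSp$ is closed. In particular, its stabilizer is reductive.
\end{thm}

\begin{proof}
Let $s\in V(K)$ be a Cartier class. By Lemma \ref{lemma-Cartier}, each invariant polynomial over $\Q$ takes a rational value at $s$. The fibre of $V\to V/\!/\GSp$ through $s$ is therefore defined over $\Q$. So is the unique closed orbit $Y$ in this fibre, and $Y$ lies in the closure of the orbit of $s$.

Choose a finite-dimensional invariant $\Q$-subspace that generates the ideal of $Y$. It defines an equivariant polynomial map $q:V\to V'$ over $\Q$ with $q^{-1}(0)=Y$. Then $q(s)$ is a Cartier class whose orbit closure contains $0$. Proposition \ref{proposition-unstable} gives $q(s)=0$, that is, $s\in Y$. The last assertion is Matsushima's criterion.
\end{proof}

\section{Hodge classes}\label{section-Hodge}

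\subsection{The local-global principle}

The implication of Theorem \ref{intro-1} from left to right holds with $t_v=s$. The converse is contained in the following statement.

\begin{thm}\label{thm-main}
Suppose that $A$ satisfies the Mumford-Tate conjecture. Let $s\in V(K)$ be a Cartier class that is Tate modulo $v$ for most $v$. Then $s$ is a Hodge class.
\end{thm}

\begin{proof}
Choose a tuple $\mathbf{h}$ of Hodge tensors whose stabilizer in $\GSp$ is $M$. The tuple $\bs=(s,\mathbf{h})$ satisfies the same hypotheses as $s$, and we denote its representation by $V$ again. By Theorem \ref{thm-closed} its orbit is closed, and its stabilizer $G\subset M$ is reductive. By Lemma \ref{lemma-Cartier}(iii) it suffices to prove $G^\circ=M$.

After enlarging $K$, the $\ell$-adic monodromy group of $A$ is connected and the decomposition of $H_{\bar K}$ into $G^\circ$-isotypic components is defined over $K$. Let $z$ be the projector onto one component. It commutes with $G^\circ$ and with $\End(A)$. We will check the hypotheses of Corollary \ref{corollary-idempotent}.

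\emph{1.Step:} $z$ preserves $F$, and preserves $C_v$ for almost all $v$.

For almost all $v$, the orbit of $\bar\bs$ over $\bar k_v$ is closed, and the identity component of its stabilizer is the reduction of $G^\circ$. The limit $\lim_{x\to0}\mu_v(x)\bar\bs$ exists by Lemma \ref{lemma-Cartier}(iv), so it lies in this orbit.

A limit along a cocharacter $\nu$ that lies in the orbit of the original vector lies in its $R_u(P_\nu)$-orbit \cite[Theorem 3.3]{BMRT}. Hence a conjugate of $\mu_v$ under $R_u(P_{\mu_v})$ fixes $\bar\bs$. This conjugate commutes with $z$, and its weight space of weight $1$ is $C_v$. The same argument with $\mu$ shows that $z$ preserves $F$ at almost all $v$, and therefore over $K$.

\emph{2.Step:} $G^\circ$ contains a maximal torus of $M$. For most $v$, the projector $z$ commutes modulo $p$ with $\varphi_v$ and $p\varphi_v^{-1}$.

At a place of degree one, $\varphi_v$ is a semisimple element of $\GSp(\Q_p)$ with the same characteristic polynomial as the $\ell$-adic Frobenius. For most $v$, its eigenvalues generate a free abelian group whose rank is that of the $\ell$-adic monodromy group (Serre, Larsen-Pink; see \cite[\S2]{Zy}). By the Mumford-Tate conjecture, $\varphi_v$ then generates a Zariski dense subgroup of a torus of dimension ${\rm rank}\,M$.

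The orbit of $\bs$ is closed, so Luna's slice theorem \cite{Lu} applies. It gives a locally closed $G$-stable subvariety $Z\subset V$ through $\bs$ such that $\GSp\times Z\to V$ is smooth and the stabilizer of each point of $Z$ is contained in $G$. We may assume that $Z$ is defined over $K$. The map remains smooth at almost all $v$.

For most $v$ there is $\mathbf{t}\in V(\Z_p)$ that is fixed by $\varphi_v$ and congruent to $\bs$. By Hensel's lemma there is $\kappa\in\GSp(\Z_p)$ with $\kappa\equiv1$ modulo $p$ and $\kappa^{-1}\mathbf{t}\in Z(\Z_p)$. Therefore
$$
\psi:=\kappa^{-1}\varphi_v\kappa\in G(\Q_p).
$$
The Zariski closure of the group generated by $\psi$ is a torus of dimension ${\rm rank}\,M$. It is contained in $G^\circ$, and in particular $\psi$ commutes with $z$. Finally, $\psi\equiv\varphi_v$ and $p\psi^{-1}\equiv p\varphi_v^{-1}$ modulo $p$.

\emph{3.Step:} By Corollary \ref{corollary-idempotent}, each $H_e$ is $G^\circ$-isotypic. We conclude by an argument that goes back to Zarhin, working over $\bar K$. Fix a maximal torus of $M$ inside $G^\circ$. The highest weight of $H_e$ has multiplicity one, so $H_e$ is irreducible under $G^\circ$.

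The roots of $G^\circ$ form a closed subsystem of the roots of $M$. If $G^\circ\neq M$, they span a proper subgroup of the root lattice. Then some element of the torus commutes with $G^\circ$ but not with $M$. By Schur's lemma this element is a scalar on each $H_e$, and so it does commute with $M$. Hence $G^\circ=M$.
\end{proof}

\begin{corollary}\label{corollary-cycles}
Let $A/K$ satisfy the Mumford-Tate conjecture, and let $s\in H^{2i}_{dR}(A/K)$. Suppose that for almost all $v$ the reduction of $s$ in $H^{2i}_{dR}(A_v/k_v)$ is the class of an algebraic cycle on $A_v$. Then $s$ is a Hodge class. If $A$ satisfies the Hodge conjecture in codimension $i$, then the assumption on $s$ holds if and only if $s$ is the class of an algebraic cycle with rational coefficients.
\end{corollary}

\begin{proof}
The crystalline class $t$ of a cycle on $A_v$ is integral, satisfies $\varphi_v(t)=p^it$, and reduces to the de Rham class of the cycle \cite{GM}. So Theorem \ref{thm-main} applies. Conversely, a cycle with class $s$ can be taken over $K$ by averaging, and it specializes at almost all $v$.
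\end{proof}

\section{De Rham-Witt cohomology}\label{section-dRW}

\subsection{Dwork congruences}

\subsubsection{}\label{subsubsection-comparison}
Let $A$ be an abelian scheme over a smooth $\Z$-algebra $R$. Write $P_S=H^{2i}_{dRW}(A/\W_S(R))$. A morphism $\mathbf{1}(-i)\to H^{2i}_{dRW}(A/\W(R))$ in $\mathcal{C}_{Q,R}$ is a compatible family of elements $x_S\in P_S$, for the finite truncation sets $S\subset Q$, such that
$$
\phi_m(x_S)=m^ix_{S/m}\qquad\text{for all $m$.}
$$
It is determined by $s=x_{\{1\}}\in H^{2i}_{dR}(A/R)$ \cite[\S3.2]{Ch}.

Let $\hat R$ be the completion of $R$ at a maximal ideal of residue characteristic $p$. A Frobenius lift $\sigma$ of $\hat R$ defines $\rho:\hat R\to W(\hat R)$ with $gh_{p^j}\circ\rho=\sigma^j$. For $S=\{1,p,\dots,p^n\}$ there is an isomorphism \cite[\S2.2]{Ch}
\begin{equation}\label{equation-comparison}
P_S\otimes_{W_{n+1}(R)}W_{n+1}(\hat R)\cong H^{2i}_{dR}(A/\hat R)\otimes_{\hat R,\rho}W_{n+1}(\hat R).
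\end{equation}
It is induced by the comparison with crystalline cohomology, which respects Frobenius \cite[\S3]{LZ}. Thus $\phi_p$ corresponds to $\varphi\otimes F_p$, where $\varphi$ is the $\sigma$-linear crystalline Frobenius.

\begin{proposition}\label{proposition-Dwork}
Let $R=\OO_K[1/N]$ be smooth over $\Z$, let $1\leq i\leq g$, and set $n=i\binom{2g}{2i}$. Suppose that $Q$ contains $p^n$ for almost all $p$. For every morphism $(x_S)$ as above, $s=x_{\{1\}}$ is a Cartier class, and it is Tate modulo $v$ for almost all $v$ of degree one.
\end{proposition}

\begin{proof}
Take $\hat R=\OO_v$ and $S=\{1,p,\dots,p^n\}$ in \eqref{equation-comparison}. For $0\leq j\leq n$ set
$$
s_j=(1\otimes\sigma^{-j}gh_{p^j})(x_S)\in H^{2i}_{dR}(A/\OO_v).
$$
We have $gh_{p^j}\circ F_p=gh_{p^{j+1}}$, and $gh_{p^{j+1}}\equiv\sigma\circ gh_{p^j}$ modulo $p^{j+1}$. Hence
\begin{equation}\label{equation-Dwork}
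s_0=s,\qquad\varphi_v(s_{j+1})=p^is_j,\qquad s_{j+1}\equiv s_j\pmod{p^{j+1}}.
\end{equation}
Taking $t=s_1$ shows that $s$ is a Cartier class.

Now let $v$ have degree one, set $r=\binom{2g}{2i}$, and suppose $p>2^r$. On $H^{2i}_{dR}$ the operator $\varphi_v$ is semisimple. Its characteristic polynomial has integer coefficients, and its roots have absolute value $p^i$. Let $q\in\Z[X]$ be this polynomial with all factors $X-p^i$ removed. Then
$$
0<|q(p^i)|\leq(2p^i)^r<p^{n+1},
$$
so ${\rm ord}_p\,q(p^i)\leq n$. By \eqref{equation-Dwork} we have $\varphi_v(s_n)\equiv p^is_n$ modulo $p^{n+i}$. Therefore
$$
t=q(\varphi_v)(s_n)/q(p^i)
$$
is integral and congruent to $s_n$, hence to $s$, modulo $p$. By semisimplicity, $\varphi_v(t)=p^it$.
\end{proof}

\begin{remark}\label{remark-weaker}
Even for $n=\infty$, the conditions \eqref{equation-Dwork} at a place $v$ do not imply $\varphi_v(s)=p^is$. They hold for every sufficiently small $s$ in the part of slopes at most $i-1$, with $s_j=(p^i\varphi_v^{-1})^j(s)$. That the equality holds for global morphisms is part of the conclusion of the next theorem.
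\end{remark}

\subsection{The Frobenius invariants}

Suppose that $R$ is a domain. An element of $H^{2i}_{dR}(A/R)\otimes\Q$ is called a Hodge class if it is one on the geometric generic fibre. By Deligne \cite{De}, such a class is horizontal, and it restricts to a Hodge class on each fibre of characteristic zero.

\begin{thm}\label{thm-dRW}
Under the assumptions of Theorem \ref{intro-2}, the classes $x_{\{1\}}$ of the morphisms $\mathbf{1}(-i)\to H^{2i}_{dRW}(A/\W(R))$ in $\mathcal{C}_{Q,R}$ are exactly the Hodge classes that lie in $H^{2i}_{dR}(A/R)$.
\end{thm}

\begin{proof}
\emph{1.Step:} Let $(x_S)$ be a morphism and $s=x_{\{1\}}$. We show that $s$ is a Hodge class.

Choose a domain $R'$, \'etale over $R\otimes\Q$, over which a basis $h_1,\dots,h_r$ of the Hodge classes of degree $2i$ of the geometric generic fibre is defined. A closed point $\xi$ of ${\rm Spec}(R')$ gives a homomorphism $R\to\OO_K[1/N]$, for a number field $K$ and a suitable $N$. Pull-back on de Rham-Witt cohomology commutes with the $\phi_m$. So Proposition \ref{proposition-Dwork} applies to $s(\xi)$.

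By Serre's form of Hilbert irreducibility \cite{Se2}, there is a Zariski dense set of $\xi$ for which $A_\xi$ has the same connected $\ell$-adic monodromy group as the generic fibre. The Mumford-Tate group of $A_\xi$ contains this group \cite{De} and is contained in the generic Mumford-Tate group. Hence $A_\xi$ satisfies the Mumford-Tate conjecture, and its Hodge classes of degree $2i$ are spanned by the $h_j(\xi)$. By Theorem \ref{thm-main}, $s(\xi)$ lies in this span.

The $h_j$ are horizontal, so they generate a subbundle. By density, $s=\sum c_jh_j$ with $c_j\in R'$. Lemma \ref{lemma-Cartier}(iii) shows that $c_j(\xi)\in\Q$ at every closed point $\xi$. This forces $c_j\in\Q$.

\emph{2.Step:} Let $s\in H^{2i}_{dR}(A/R)$ be a Hodge class. We construct $(x_S)$.

The maps $\phi_m$, followed by restriction to $\{1\}$, identify $P_S\otimes\Q$ with $\prod_{m\in S}H^{2i}_{dR}(A/R)\otimes\Q$. Let $x_S$ correspond to $(m^is)_{m\in S}$. These elements are compatible and satisfy $\phi_m(x_S)=m^ix_{S/m}$. It remains to prove $x_S\in P_S$. As in the construction of the trace map in \cite[\S3.3]{Ch}, this can be checked after passing to each $\hat R$, and for $S=\{1,p,\dots,p^l\}$ only.

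We claim that $\varphi(s)=p^is$ over $\hat R$. The difference of the two sides is horizontal. It therefore suffices to check the equality in the crystalline cohomology of the closed fibre, by means of one point of $\hat R$ with values in the Witt vectors of the residue field. As $R$ is smooth, this point can be chosen algebraic over $\Q$. There the equality is the theorem of Ogus and Blasius \cite{Og}, \cite{Bl}.

Consequently, the element $s\otimes1$ of the right hand side of \eqref{equation-comparison} has the components $(p^{ij}s)_j$. It equals $x_S$, which is thus integral.
\end{proof}

\end{document}
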